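\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\ind}{\mathbf 1}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}\newcommand{\bb}{\mathfrak b}\newcommand{\bm}{\mathbf m}
\newcommand{\Teq}{T_{\mathrm{eq}}}\newcommand{\Tme}{T_{\mathrm{melt}}}
\newcommand{\Tloc}{T_{\mathrm{loc}}}\newcommand{\Tmix}{T_{\mathrm{mix}}^{N,k}}
\DeclareMathOperator{\ent}{ent}\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\avg}{avg}\DeclareMathOperator{\erf}{erf}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}\newtheorem{remark}{Remark}
\newtheorem*{assump}{Assumption}

\title{Cutoff for the symmetric zero-range process with monotone rates in every dimension}
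\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the symmetric zero-range process on $(\Z/N\Z)^d$ at positive density has a cutoff, for every dimension and every non-decreasing Lipschitz rate. The case of the unit rate answers a question of Merle and Salez. The process mixes when its hydrodynamic equation reaches equilibrium. This time is the sum of the time needed to melt the condensates and of an explicit multiple of $N^2\log N$. Whenever it is $O(N^2\log N)$, which is always so for $d\le2$, the window is $N^2$ and the profile is Gaussian. The main tools are a quantitative hydrodynamic limit from arbitrary configurations and an entropy inequality with an asymptotically optimal constant.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Model}
Let $d\ge1$, $\T=(\Z/N\Z)^d$ and $n=N^d$. For a finite set $B$, let $\Omega_{B,j}$ be the set of $\eta\in\N^B$ with $\sum_x\eta_x=j$. Given $g:\N\to[0,\infty)$ with $g(0)=0<g(1)$, Spitzer's symmetric zero-range process \cite{Spi} is the Markov chain on $\Omega_{\T,k}$ with generator
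\[
\mathcal Af(\eta)=\sum_{x\in\T}\sum_{y\sim x}g(\eta_x)\big(f(\eta-\delta_x+\delta_y)-f(\eta)\big).
\]
It is reversible for $\pi=\pi_{\T,k}$, where $\pi_{B,j}(\eta)$ is proportional to $\prod_{x\in B}1/g(\eta_x)!$ and $g(i)!=g(1)\cdots g(i)$.

\subsection{Mixing time and cutoff phenomenon}
Let $P_t^\eta$ be the law at time $t$ of the process started from $\eta$, and set
\[
d^\eta_{N,k}(t)=\|P_t^\eta-\pi\|_{\mathrm{TV}},\qquad d_{N,k}=\max_\eta d^\eta_{N,k},\qquad \Tmix(\theta)=\inf\{t:d_{N,k}(t)\le\theta\}.
\]
We let $N\to\infty$ with $\rho:=k/n\to\alpha\in(0,\infty)$. Cutoff means that the leading order of $\Tmix(\theta)$ is the same for all $\theta\in(0,1)$.

\subsection{Previous results}
On the complete graph, cutoff was proved by Merle and Salez \cite{MS} for the unit rate $g=\ind_{\{\cdot\ge1\}}$, by Hermon and Salez \cite{HS} for bounded monotone rates, and by Tran \cite{Tran} for a class of unbounded ones. There the mixing time is the time needed to dissolve the highest pile. In dimension one the unit rate process maps to the exclusion process. For the latter, Lacoin \cite{Lac} found the cutoff profile on the circle, and Labb\'e and Lacoin \cite{LL} proved cutoff in the asymmetric case. Rameh \cite{Ram} treated non-constant rates for the asymmetric process on a segment. Under conditions on the flux and on the bias, that paper shows that cutoff occurs at the macroscopic equilibrium time, by means of a hydrodynamic limit for irregular data. It is the starting point of the present work.

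For the symmetric process on a lattice, the spectral gap is known to be of order $N^{-2}$ for linearly growing rates \cite{LSV} and for the unit rate \cite{Mor}. The logarithmic Sobolev constant has the same order for linearly growing rates \cite{DP}. Such bounds do not give cutoff. Cutoff on tori of dimension $d\ge2$ is asked for in \cite[Section 1.4]{MS}, and again, for the unit rate, in \cite[Problem 2.6]{Sal}. Chen \cite{Chen} recently solved the corresponding problem for symmetric exclusion. His proof uses negative dependence and the linear evolution of the one-site marginals, and neither is available here.

\subsection{Our contribution}
We prove cutoff for all $d$ and all monotone Lipschitz rates, with no convexity or growth assumption. As in \cite{Ram}, the mixing time is read off the hydrodynamic equation. There are two difficulties. First, the equation is nonlinear and has to be followed until the density is within $n^{-1/2}$ of a constant, far below the precision of a hydrodynamic limit. Second, the worst initial configurations carry condensates, on which the diffusivity may degenerate.

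Several known ideas enter the proof. They are the use of the $H^{-1}$ norm in hydrodynamics \cite{CY,GOVW}, two-scale decompositions of the entropy \cite{LY,GOVW}, the reduction of the Dirichlet form to that of one particle \cite{HS2}, the Bochner identity of \cite{BCDP}, the exponential tilt of \cite{Lac}, and Aleksandrov's reflection principle. A quantitative hydrodynamic limit in a non-degenerate setting was obtained in \cite{MMM}.

\section{Main results}
\begin{assump}
The rate $g$ is non-decreasing, $g(0)=0<g(1)$, and $g^\star:=\sup_i(g(i+1)-g(i))$ is finite.
\end{assump}
Put $\bar g=\sup g\in(0,\infty]$. For $r\ge0$ there is a unique $\Phi(r)\in[0,\bar g)$ such that the law $\nu_r(i)\propto\Phi(r)^i/g(i)!$ has mean $r$. Let $\chi(r)$ be its variance. With $\Delta w(x)=\sum_{y\sim x}(w(y)-w(x))$, the hydrodynamic equation is
\begin{equation}\label{HE}\tag{HE}
\partial_tu=\Delta\Phi(u)\quad\text{on }\T,\qquad u_0=\eta.
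\end{equation}
We denote its solution by $u^\eta_t$ or $u_t$. Norms and scalar products refer to counting measure, and $\|\cdot\|=\|\cdot\|_2$. If $\sum v=0$, we set $\|v\|_{-1}^2=\langle v,(-\Delta)^{-1}v\rangle$. A macroscopic perturbation has $\|v\|_{-1}^2\asymp nN^2$, so the following is a hydrodynamic limit with a polynomial rate.

\begin{theorem}\label{T1}
There are $b_0=b_0(d)\in(0,1)$ and $C<\infty$ such that, for all large $N$, all initial configurations $\eta\in\Omega_{\T,k}$ and all $t\ge0$, the process $(\eta(t))$ satisfies
\[
\E\|\eta(t)-u^\eta_t\|_{-1}^2\le Cn^{1-b_0}(t+N^2).
\]
\end{theorem}

Define the macroscopic equilibrium time
\[
\Teq=\min\big\{t:\ \|u^\eta_t-\rho\|\le1\text{ for all }\eta\in\Omega_{\T,k}\big\}.
\]

\begin{theorem}[Cutoff]\label{T2}
For every $d\ge1$, $\alpha>0$ and $\theta\in(0,1)$, we have $\Tmix(\theta)/\Teq\to1$.
\end{theorem}

Say that a solution has \emph{melted} once $\max_xu_t(x)\le4\alpha+1$, and let $\Tme$ be the first time at which all the $u^\eta$ have melted. Let $\Gamma=(-\Delta)^{-1}(\delta_0-1/n)$ be the Green function of zero mean. Recall that $\Gamma(0)\sim\frac1{2\pi}\log N$ for $d=2$. For $d\ge3$, $\Gamma(0)$ tends to the value $\Gamma_d$ at the origin of the Green function of $-\Delta$ on $\Z^d$.

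\begin{theorem}\label{T3}
We have $\displaystyle\Teq\sim\Tme+\frac{d\,N^2\log N}{8\pi^2\Phi'(\alpha)}$. Moreover:
\begin{enumerate}
\item[(a)] If $g(i)/i^{1-2/d}\to\infty$, then $\Tme=o(N^2\log N)$. This covers all rates for $d=1$ and all unbounded rates for $d=2$.
\item[(b)] If $\bar g<\infty$ and $d\ge2$, then $\displaystyle\Tme\sim n\Gamma(0)\int_0^\alpha\frac{dr}{\bar g-\Phi(r)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Profile]\label{T4}
Suppose that $\Teq=O(N^2\log N)$. This holds if $d\le2$ or if $\inf_{i\ge1}g(i)/i^{1-2/d}>0$. Then there is $c>0$ such that
\[
\max_\eta\ \sup_{t\ge\Teq-cN^2\log N}\left|d^\eta_{N,k}(t)-\erf\left(\frac{\|u^\eta_t-\rho\|}{\sqrt{8\chi(\alpha)}}\right)\right|\longrightarrow0,
\]
where $\erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-y^2}dy$. Furthermore, for every $z\in\R$,
\[
d_{N,k}(\Teq+zN^2)\longrightarrow\erf\left(\frac{e^{-4\pi^2\Phi'(\alpha)z}}{\sqrt{8\chi(\alpha)}}\right).
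\]
\end{theorem}

\begin{remark}
For the unit rate, $\Phi(r)=r/(1+r)$, and therefore
\[
\Tmix(\theta)\sim
\begin{cases}
\frac{(1+\alpha)^2}{8\pi^2}\,N^2\log N,&d=1,\\[3pt]
\Big(\frac{2\alpha+\alpha^2}{4\pi}+\frac{(1+\alpha)^2}{4\pi^2}\Big)N^2\log N,&d=2,\\[3pt]
\Gamma_d\big(\alpha+\frac{\alpha^2}2\big)N^d,&d\ge3.
\end{cases}
\]
The first line agrees with \cite{Lac}, and $\alpha+\alpha^2/2$ is the mean-field constant of \cite{MS}. In dimension two both mechanisms contribute.
\end{remark}

\begin{remark}
When $\Teq\gg N^2\log N$ we obtain cutoff, but we do not identify the window.
\end{remark}

\subsection{Organisation of the paper}
Section \ref{S3} collects the tools, and Section \ref{S4} proves Theorem \ref{T1}. In Section \ref{S5} we deduce Theorems \ref{T2} and \ref{T4} from Theorem \ref{T3} and three propositions. The statements about \eqref{HE} are proved in Section \ref{S6} and the entropy inequalities in Section \ref{S7}. The appendix contains the proofs of two elementary lemmas.

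Constants $c,C$ depend only on $d,g,\alpha$, and on the implied constant when we assume $\Teq=O(N^2\log N)$. We always take $N$ large, and all estimates are uniform in the initial configuration. All arguments apply along subsequences of $N$.

\section{Preliminaries}\label{S3}
We write
\[
\omega=N^2\log N,\qquad\lambda=2-2\cos(2\pi/N),\qquad\gamma=\lambda\Phi'(\rho),\qquad\chi=\chi(\rho).
\]
Thus $\frac{\log n}{2\gamma}$ is equivalent to the second term in Theorem \ref{T3}. Let $\Pi$ be the orthogonal projection on the eigenspace of $-\Delta$ for the eigenvalue $\lambda$.

\subsection{One-site marginals}
Let $\zeta$ have law $\nu_r$. Then $\nu_r[g(\zeta)f(\zeta-1)]=\Phi(r)\nu_r[f]$. The function $\Phi$ is smooth on $[0,\infty)$, with $0<\Phi'\le g^\star$ and $\chi(r)=\Phi(r)/\Phi'(r)$. Put
\[
J(r)=\int_\rho^r\log\frac{\Phi(s)}{\Phi(\rho)}\,ds,\qquad\text{so that}\quad J(r)=\frac{(r-\rho)^2}{2\chi}+O(|r-\rho|^3)\ \text{near }\rho.
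\]
Uniformly for $r$ in a compact subset of $(0,\infty)$, the law $\nu_r$ has exponential tails and
\begin{equation}\label{crude}
-\log\nu_r(i)\le C(1+i)\log(2+i).
\end{equation}
The local limit theorem \cite[Appendix 2]{KL} and a change of measure give, with the same uniformity,
\begin{equation}\label{llt}
\nu_r^{*m}(j)=\frac{1+O(1/m)}{\sqrt{2\pi m\chi(r)}}\quad\text{if }|j-rm|\le1,\qquad\quad\nu_\rho^{*m}(j)=e^{-mJ(j/m)}\nu_{j/m}^{*m}(j).
\end{equation}

\begin{lemma}\label{stein}
Let $u>0$, $\varphi=\Phi(u)$, let $h>2u$ be an integer, and put $u_h=\nu_u[\zeta\wedge h]$.
\begin{enumerate}
\item[(a)] For all $i$, $(i-u)(g(i)-\varphi)\ge-\varphi$. If $u\ge\alpha$, then $\Phi(u)\ge c\,g(\lceil u\rceil)$.
\item[(b)] We have $g(h)\ge\varphi$ and $0\le u-u_h\le u\,\nu_u(\zeta\ge h)\le u^2/h$.
\item[(c)] There is $\tau:\N\to[0,Ch(1+u)]$, with $\tau(i)\ge\nu_u(i+1)/\varphi$ for $i<h$, such that
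\[
g(i)\tau(i-1)-\varphi\tau(i)=i\wedge h-u_h\qquad\text{for all }i\ge0.
\]
\end{enumerate}
\end{lemma}
Here and below, a term containing the factor $g(0)$ is zero.

\subsection{Inequalities for one particle}
An \emph{$\ell$-box} is a box whose sides lie in $[\ell,2\ell]$. Let $\cD_B(w)$ be the sum of $(w_x-w_y)^2$ over the edges of $B$, and $\cD=\cD_\T$. Set $\kappa=\min(1,2/d)$ and
\[
\Lambda_\ell=\ell^2\ \ (d=1),\qquad\Lambda_\ell=\ell^2\log\ell\ \ (d=2),\qquad\Lambda_\ell=\ell^2\max_{1\le i\le\ell^d}\frac{i^{1-2/d}}{g(i)}\ \ (d\ge3).
\]
Note that $\Lambda_\ell/\ell^2$ is non-decreasing. We abbreviate $\Lambda=\Lambda_N$. For $F:\T\to\R_+$, let $\ent(F)=\sum_xF_x\log(F_x/\avg F)$, where $\avg$ is the spatial average.

\begin{lemma}\label{one}\hfill
\begin{enumerate}
\item[(a)] For $A\subset\T$, $\ \sum_Aw^2\le C(|A|/n)^{1/(d+1)}\big(\|w\|^2+N^2\cD(w)\big)$.
\item[(b)] Let $B$ be an $\ell$-box and $z:B\to\R_+$, with $S=\sum z=O(\ell^d)$. If $w$ has zero mean, or vanishes on half of $B$, then
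\[
\sum_{z_x>0}\frac{z_x}{g(\lceil z_x\rceil)}w_x^2\le C\Lambda_\ell\,(S/\ell^d)^\kappa\,\cD_B(w).
\]
\item[(c)] $\ent(F)\le\big(\frac{N^2}{8\pi^2}+1\big)\sum_{\text{edges }xy}(F_x-F_y)(\log F_x-\log F_y)$.
\item[(d)] $\big|\sqrt{\ent F}-\sqrt{\ent F'}\big|\le C\sqrt{\log n}\,\|\sqrt F-\sqrt{F'}\|$.
\end{enumerate}
\end{lemma}

\subsection{Tagging a particle}
For a probability $\mu$ on configurations of $j$ particles, and a configuration $\xi$ of $j-1$ particles, put $\hat\mu(\xi,x)=g(\xi_x+1)\mu(\xi+\delta_x)$. Then, for any function $a$,
\begin{equation}\label{lift}
\E_\mu\sum_xg(\eta_x)\,a(\eta-\delta_x,x)=\sum_{\xi,x}\hat\mu(\xi,x)\,a(\xi,x).
\end{equation}
For $\mu=\pi_{B,j}$, $\hat\mu(\xi,x)$ is a constant multiple of $\pi_{B,j-1}(\xi)$. Hence the Dirichlet form of the square root of the density, and its mean-field version, are
\[
D_B(\mu)=\sum_\xi\cD_B\big(\sqrt{\hat\mu(\xi,\cdot)}\big),\qquad Q_B(\mu)=\sum_\xi\sum_{x\in B}\Big(\sqrt{\hat\mu(\xi,x)}-\avg_B\sqrt{\hat\mu(\xi,\cdot)}\Big)^2.
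\]
On an $\ell$-box, Poincar\'e's inequality gives $Q_B\le C\ell^2D_B$. On the torus we write $D=D_\T$, $H(\mu)=H(\mu|\pi)$ for the relative entropy, and
\[
I(\mu)=\sum_\xi\sum_{\text{edges }xy}\big(\hat\mu(\xi,x)-\hat\mu(\xi,y)\big)\log\frac{\hat\mu(\xi,x)}{\hat\mu(\xi,y)}\ \ge\ 4D(\mu).
\]
If $\mu_t$ is the law of the process, then $\frac d{dt}H(\mu_t)=-I(\mu_t)$. By \eqref{crude},
\begin{equation}\label{budget}
\int_0^\infty I(\mu_t)\,dt\le H(\mu_0)\le Cn\log n.
\end{equation}

Let $B$ be a set of $m$ sites. We put $G=G_B=\avg_{x\in B}g(\eta_x)$ and
\[
\bb\psi(i)=g(i)\psi(i-1)-G\,\psi(i).
\]
The next lemma says that each site is nearly in equilibrium at the random fugacity $G$. It takes the place of the one-block and two-block estimates.

\begin{lemma}[Integration by parts]\label{ibp}
If $f$ is $1$-Lipschitz and $|\psi_x|\le T$ for all $x\in B$, then
\[
\Big|\E_\mu f(G)\sum_{x\in B}\bb\psi_x(\eta_x)\Big|\le CT\Big(\sqrt{mQ_B(\mu)\,\E_\mu\big[G(f(G)^2+m^{-2})\big]}+\E_\mu\big[G(1+|f(G)|)\big]\Big).
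\]
\end{lemma}
\begin{proof}
Consider $\Sigma=\frac1m\sum_\xi\sum_{x,y\in B}f(G(\xi))\psi_x(\xi_x)\big(\hat\mu(\xi,x)-\hat\mu(\xi,y)\big)$. Removing a particle changes $G$ by at most $g^\star/m$ and affects only one of the terms $\psi_x$. So by \eqref{lift}, $\Sigma$ differs from the expectation on the left by at most $CT\E_\mu[G(1+|f(G)|)]$. Writing $a-b=(\sqrt a-\sqrt b)(\sqrt a+\sqrt b)$ and using the Cauchy--Schwarz inequality,
\[
\Sigma^2\le8T^2Q_B(\mu)\sum_\xi\sum_{x\in B}f(G(\xi))^2\hat\mu(\xi,x).
\]
A second use of \eqref{lift} concludes.
\end{proof}

The \emph{$L$-partition} of $\T$ consists of $L^d$ boxes with sides $\lfloor N/L\rfloor$ or $\lceil N/L\rceil$. A box $B$ has $m_B$ sites, $M_B$ particles and density $\rho_B=M_B/m_B$. Let $p$ and $p_\pi$ be the laws of $M=(M_B)$ under $\mu$ and $\pi$, so that
\begin{equation}\label{ppi}
p_\pi(M)=\prod_B\nu_\rho^{*m_B}(M_B)\Big/\nu_\rho^{*n}(k).
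\end{equation}
Let $\mu^B$ be the law of the configuration in $B$ given the configuration outside $B$. The measure $\pi(\cdot|M)$ is a product, so tensorisation of the entropy gives the first of the following bounds. The second follows from the definition of $D$.
\begin{equation}\label{split}
H(\mu)\le H(p|p_\pi)+\sum_B\E_\mu H(\mu^B|\pi_{B,M_B}),\qquad\sum_B\E_\mu D_B(\mu^B)\le D(\mu).
\end{equation}

\section{Hydrodynamic limit on the torus}\label{S4}
Solutions of \eqref{HE} conserve mass and are positive for $t>0$. Their maximum is non-increasing, and so is $\sum_xF(u_t(x))$ for every convex $F$. For a probability $\mu$ on $\Omega_{\T,k}$ and $u:\T\to(0,\infty)$, define
\[
W(\mu,u)=\E_\mu\sum_x\Big[g(\eta_x)-(\eta_x-u_x)\big(g(\eta_x)-\Phi(u_x)\big)\Big].
\]
We have $\mathcal A\eta=\Delta g(\eta)$ and $\sum_{y\sim x}\|\delta_y-\delta_x\|_{-1}^2=2(1-1/n)$. Therefore, for any solution of \eqref{HE} of mass $k$ and any initial law,
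\begin{equation}\label{ito}
\frac d{dt}\E\|\eta(t)-u_t\|_{-1}^2\le2W(\mu_t,u_t).
\end{equation}

\begin{lemma}\label{LW}
If $\sum u\le k$, then $W(\mu,u)\le n^{-b_0}Z$, where $Z=n+N^2D(\mu)+N^2\cD\big(\sqrt{\Phi(u)}\big)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Summation by parts gives $\frac d{dt}\sum J(u_t)\le-4\cD(\sqrt{\Phi(u_t)})$, and $\sum J(u_0)\le Cn\log n$. We integrate \eqref{ito} using this, Lemma \ref{LW} and \eqref{budget}. Decreasing $b_0$ absorbs the logarithm.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LW}]
Put $a=N^{1/(4d+16)}$, $h=\lceil a^3\rceil$ and $K=g^\star\lceil a^{2d+2}\rceil$. We use the $\lfloor\sqrt N\rfloor$-partition, and $G$ refers to the box of the site under consideration. Note that $\sum_xg(\eta_x)\le g^\star k$. Applying Lemma \ref{one}(a) to $\sqrt{\hat\mu(\xi,\cdot)}$ and the set $\{x:\xi_x\ge j\}$, and summing over $\xi$, we obtain
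\begin{equation}\label{tall}
\E_\mu\sum_xg(\eta_x)\ind_{\eta_x>j}\le Cj^{-1/(d+1)}Z.
\end{equation}

\emph{Sites with $u_x>a$.} By Lemma \ref{stein}(a), the summand in $W$ is at most $g(\eta_x)+\Phi(u_x)$. There are at most $k/a$ such sites. Lemma \ref{one}(a), applied to $\sqrt{\hat\mu(\xi,\cdot)}$ and to $\sqrt{\Phi(u)}$, bounds their contribution by $Ca^{-1/(d+1)}Z$.

\emph{Sites with $u_x\le a$.} Write $i=\eta_x$, $u=u_x$, $\varphi=\Phi(u)\le K$ and $\psi(i)=i\wedge h-u\ge-a$. The summand is $\varphi(i-u)-g(i)(i-1-u)$. Since $i-u=\psi(i)+(i-h)_+$ and $\varphi\le g(h)$, it is at most
\[
g(i)\ind_{i>h}-\bb\psi(i)+(\varphi-G)\psi(i)\le g(i)\ind_{i>h}-\bb\psi(i)+a(G-K)_++(\varphi-G\wedge K)\psi(i).
\]
By Lemma \ref{stein}(c), $\psi=\bb\tau+(G-\varphi)\tau-(u-u_h)$. The product $(\varphi-G\wedge K)(G-\varphi)\tau$ is non-positive. So the summand is at most
\[
g(i)\ind_{i>h}+a(G-K)_++G/a+\bb(\varphi\tau-\psi)(i)-(G\wedge K)\,\bb\tau(i).
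\]
By convexity, the sum over all sites of $(G-K)_+$ is at most $\sum_xg(\eta_x)\ind_{\eta_x>K/g^\star}$. By \eqref{tall}, the first three terms thus contribute at most $Ca^{-1/(d+1)}Z$. For the last two we apply Lemma \ref{ibp} in each box, with $T=Cha^2$ and with zero test functions at the sites where $u_x>a$. As $\sum_BQ_B\le CND(\mu)$, their contribution is at most
\[
Cha^2K\big(\sqrt{nND(\mu)}+n/\sqrt N\big)\le Ca^{2d+7}N^{-1/2}Z=CZ/a.\qedhere
\]
\end{proof}

\section{Proof of lower and upper bounds on the mixing time}\label{S5}
\subsection{Three estimates}
Write $v_t=u_t-\rho$ and $A(t)=\sqrt n\,e^{-\gamma(t-\Tme)}$.

\begin{proposition}[Macroscopic behaviour]\label{Pmac}\hfill
\begin{enumerate}
\item[(a)] $\Teq\le C\Lambda\log n$ and $\Lambda\le C(\Teq+\omega)$.
\item[(b)] If $\|v_t\|_{-1}^2\le\delta n\Lambda$ with $\delta\le1$, then $\|v_{t'}\|\le1$ at time $t'=t+C(\omega+\delta^{1/(d+1)}\Lambda)$.
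\item[(c)] For $t\ge s\ge\Tme$,
\[
\|v_s\|_\infty\le CA(s)/\sqrt n,\qquad\|v_t-e^{-\gamma(t-s)}\Pi v_s\|\le CA(t)\big(A(s)/\sqrt n\big)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proposition}[Entropy in a box]\label{Pbox}
Let $B$ be an $\ell$-box with $m$ sites, where $\ell$ is large. Let $r=j/m\in[\alpha/2,2\alpha]$ and $\varphi=\Phi(r)$. Every probability $\mu$ on $\Omega_{B,j}$ satisfies
\begin{align}
H(\mu|\pi_{B,j})+m(\E_\mu G-\varphi)^2&\le C(\log m)^{12}\Lambda_\ell D_B(\mu)+C/m,\label{box1}\\
H(\mu|\pi_{B,j})&\le C(\log m)^{12}\Big(Q_B(\mu)+\sqrt{m(Q_B(\mu)+1)}+m(\varphi-\E_\mu G)_+\Big).\label{box2}
\end{align}
\end{proposition}

\begin{proposition}[Sharp entropy inequality]\label{Psharp}
Fix $\beta\in(0,1/2]$ and let $b=\beta/(20d)$. For large $N$, every probability $\mu\le\exp(n^{1-\beta})\,\pi$ satisfies
\begin{align}
H(\mu)&\le\Big(\frac1{2\gamma}+n^{-b}\Lambda\Big)I(\mu)+n^{-b},\label{sharp}\\
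\big\|\Pi\,\E_\mu[g(\eta)-\Phi'(\rho)\eta]\big\|^2&\le n^{-b}\big(\Lambda I(\mu)+1\big).\label{drift}
\end{align}
\end{proposition}

Theorem \ref{T1} will bring the entropy below $n$ by a small power, and Proposition \ref{Psharp} then takes over. In this section we fix $b_1=b_0/(2d+12)$, $\beta=b_1/10$ and $b=\beta/(20d)$.

\begin{lemma}\label{Lent}
Let $\sum u=k$, $\|u-\rho\|_\infty\le\alpha/5$ and $\E_\mu\|\eta-u\|_{-1}^2\le n^{1-b_0/2}N^2$. Suppose also that $\Lambda\le n^{b_1}N^2$ and $N^2I(\mu)\le Cn\log n$. Then $H(\mu)\le\sum_xJ(u_x)+n^{1-b_1/2}$.
\end{lemma}
\begin{proof}
Use the $L$-partition with $L=\lfloor n^{b_1}\rfloor$, and put $u(B)=\sum_Bu$. Let $\psi_B$ equal $1$ on $B$ and decay linearly to $0$ over a distance $N/L^2$. Then $\cD(\psi_B)\le Cm_BL^4/N^2$ and $M_B-u(B)\le\langle\psi_B,\eta-u\rangle+Cm_B/L$. The differences $M_B-u(B)$ sum to zero, so
\[
\sum_B\E_\mu|M_B-u(B)|\le CL^{2+d/2}n^{1-b_0/4}+Cn/L\le Cn^{1-b_1}.
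\]
In \eqref{split} we bound $H(p|p_\pi)$ by $-\sum_B\E_\mu\log\nu_\rho^{*m_B}(M_B)$. If $\rho_B\notin[\alpha/2,2\alpha]$, then by \eqref{crude} the two terms attached to $B$ are at most
\[
C(m_B+M_B)\log n\le C|M_B-u(B)|\log n.
\]
Otherwise \eqref{llt}, the convexity of $J$ and \eqref{box1} bound their sum by
\[
\sum_{x\in B}J(u_x)+C|M_B-u(B)|+C\log n+C(\log n)^{12}L^{-2}\Lambda D_B(\mu^B).
\]
It remains to take expectations and sum over $B$.
\end{proof}

\emph{Truncation.} Suppose that $H(\mu)\le Cn^{1-2\beta}$. Since $\E_\mu\log_+(\mu/\pi)\le H(\mu)+1$, the event $\{\mu/\pi\le\frac12\exp(n^{1-\beta})\}$ has probability at least $1-Cn^{-\beta}$. The measure $\mu'$ conditioned on this event satisfies
\begin{equation}\label{trunc}
\mu'\le(1+Cn^{-\beta})\mu,\qquad H(\mu')\le(1+Cn^{-\beta})(H(\mu)+\log2),\qquad\mu'\le\exp(n^{1-\beta})\pi.
\end{equation}
The dynamics preserves the first and the last inequality. So the evolution of $\mu'$ stays within $o(1)$ of that of $\mu$ in total variation, and Proposition \ref{Psharp} applies to it at all times.

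\subsection{The diffusive regime}
\begin{proof}[Proof of Theorem \ref{T4}]
The sufficient conditions for $\Teq=O(\omega)$ follow from Theorem \ref{T3} and Proposition \ref{Pmac}(a). Assume now that $\Teq=O(\omega)$, so that $\Tme$ and $\Lambda$ are $O(\omega)$. Fix the initial configuration.

Define $t_1$ by $A(t_1)=n^{1/2-\beta}$. By \eqref{budget} there is $s\in[t_1,t_1+N^2]$ with $N^2I(\mu_s)\le Cn\log n$. Theorem \ref{T1}, Lemma \ref{Lent} and Proposition \ref{Pmac}(c) give
\[
H(\mu_s)\le\frac{\|\Pi v_s\|^2}{2\chi}+Cn^{-\beta}A(s)^2.
\]
Truncate $\mu_s$ as above and let $(\mu'_t)_{t\ge s}$ be the evolution of the truncated measure. Put $X=\Pi\eta/\sqrt\chi$, $\bm_t=\E_{\mu'_t}X$ and $H_t=H(\mu'_t)$. Since $\|\Pi w\|^2\le\lambda\|w\|_{-1}^2$, Theorem \ref{T1} and \eqref{trunc} yield
\[
\|\bm_s-\Pi v_s/\sqrt\chi\|\le Cn^{-\beta}A(s),\qquad H_s\le\tfrac12\|\bm_s\|^2+Cn^{-\beta}A(s)^2.
\]

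Let $s\le t\le N^2\log^2n$. By \eqref{sharp} and Gr\"onwall's lemma,
\[
H_t\le(1+n^{-b/2})e^{-2\gamma(t-s)}H_s+n^{-b}.
\]
Next, $\mathcal AX=-\lambda\Pi g(\eta)/\sqrt\chi$, so \eqref{drift} gives $\|\dot\bm_t+\gamma\bm_t\|\le C\lambda n^{-b/2}(\Lambda I(\mu'_t)+1)^{1/2}$. The integral of this bound over $[t,t+N^2]$ is at most $Cn^{-b/2}(H_t\log n+1)^{1/2}$. Duhamel's formula then shows that
\[
\|\bm_t-e^{-\gamma(t-s)}\bm_s\|\le n^{-b/3}(A(t)+1).
\]
Together with Proposition \ref{Pmac}(c), these estimates imply, uniformly over the $t\le N^2\log^2n$ such that $A(t)\le n^{b/8}$,
\begin{equation}\label{match}
H_t\le\tfrac12\|\bm_t\|^2+o(1),\qquad\sqrt\chi\,\|\bm_t\|=\|v_t\|+o(1)=e^{-\gamma(t-s)}\|\Pi v_s\|+o(1).
\end{equation}
By Theorem \ref{T3}, the condition $A(t)\le n^{b/8}$ holds for $t\ge\Teq-c\omega$.

We now identify $\mu'_t$. For $\bm$ in the range of $\Pi$ with $\|\bm\|=O(1)$, let $\pi^\bm\propto e^{\langle\bm,X\rangle}\pi$. We have $\sum_x\bm(x)=0$ and $\|\bm\|_\infty=O(n^{-1/2})$. Hence $\log\nu_\rho^{\otimes\T}[e^{\langle\bm,X\rangle}]=\frac12\|\bm\|^2+o(1)$. Under the tilted product measure, the number of particles has mean $k+O(1)$ and variance $(1+o(1))\chi n$. By the local limit theorem for independent summands \cite[Chapter VII]{Pet}, the tilt multiplies the probability of having $k$ particles by $1+o(1)$. Thus
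\[
\log\pi[e^{\langle\bm,X\rangle}]=\tfrac12\|\bm\|^2+o(1).
\]
In particular $X$ is asymptotically standard Gaussian under $\pi$, with convergent exponential moments, and $\|\pi^\bm-\pi\|_{\mathrm{TV}}=\erf(\|\bm\|/\sqrt8)+o(1)$. If $\|v_t\|=O(1)$, then \eqref{match} gives
\[
H(\mu'_t|\pi^{\bm_t})=H_t-\|\bm_t\|^2+\log\pi[e^{\langle\bm_t,X\rangle}]=o(1),
\]
and Pinsker's inequality proves the first assertion at such times. It extends to the times at which $\|v_t\|$ is large, and to $t>N^2\log^2n$, because $d^\eta_{N,k}(t)$ and $\|v_t\|$ are continuous and non-increasing.

Finally, the last identity in \eqref{match} shows that $\max_\eta\|v_{\Teq+zN^2}\|=e^{-\gamma zN^2}+o(1)$. This gives the second assertion.
\end{proof}

\subsection{The condensed regime}
\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T3}, $\Teq\ge c\omega$. Along subsequences on which $\Teq=O(\omega)$, Theorem \ref{T4} gives the result. We may thus assume that $\Teq/\omega\to\infty$, and then $\Lambda\le C\Teq$. By Theorem \ref{T1} and Proposition \ref{Pmac}(a), for every initial law,
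\begin{equation}\label{late}
\E\|\eta(t)-\rho\|_{-1}^2\le Cn^{1-b_0}\Lambda\log n\qquad\text{for }\Teq\le t\le\Teq+N^2+\Lambda.
\end{equation}
In particular, this bound holds under $\pi$.

\emph{Lower bound.} Apply Proposition \ref{Pmac}(b) with $\delta=n^{-b_0/2}$. It provides an initial configuration and a time $t=(1-o(1))\Teq$ with $\|v_t\|_{-1}^2>\delta n\Lambda$. By Theorem \ref{T1}, the event $\{\|\eta-\rho\|_{-1}^2>\delta n\Lambda/4\}$ has probability $1-o(1)$ at time $t$. By \eqref{late}, it has probability $o(1)$ under $\pi$.

\emph{Upper bound.} We claim that $H(\mu_s)\le n^{1-2\beta}$ for some $s\le(1+o(1))\Teq$. If $\Lambda\le n^{b_1}N^2$, this follows from \eqref{budget}, \eqref{late} and Lemma \ref{Lent} with $u\equiv\rho$, at some time $s\in[\Teq,\Teq+N^2]$.

If $\Lambda>n^{b_1}N^2$, consider
\[
\Xi_s=n^{-b_0}\big(n+N^2D(\mu_s)\big)-W(\mu_s,\rho),
\]
which is non-negative by Lemma \ref{LW}. We average over $s\in[\Teq,\Teq+n^{-b_1/2}\Lambda]$ and use \eqref{ito} with $u\equiv\rho$, \eqref{late} and \eqref{budget}. We find a time $s$ in this interval such that
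\[
\Xi_s\le n^{1-b_0/2},\qquad N^2D(\mu_s)\le Cn^{1-b_1/2}\log n.
\]
Now test Lemma \ref{LW} with the constant $\rho'=\rho-n^{-b_0/4}$. With $G=G_\T$, a direct computation gives
\[
n(\rho-\rho')\big(\Phi(\rho')-\E_{\mu_s}G\big)=W(\mu_s,\rho')-W(\mu_s,\rho)\le\Xi_s.
\]
Hence $\Phi(\rho)-\E_{\mu_s}G\le Cn^{-b_0/4}$. Inequality \eqref{box2}, with $\T$ viewed as a box, yields $H(\mu_s)\le n^{1-b_1/5}$. This proves the claim.

We truncate $\mu_s$ and apply \eqref{sharp}. The entropy becomes $o(1)$ after a further time $C(N^2+n^{-b}\Lambda)\log n=o(\Teq)$, and Pinsker's inequality concludes.
\end{proof}

\section{Evolution of the macroscopic profile}\label{S6}
In this section we prove Proposition \ref{Pmac} and Theorem \ref{T3}. We write $\varphi=\Phi(u)$.

\subsection{Decay of the energy}
Let $\cE=\|v\|_{-1}^2$ and $\cW=\sum v\,(\varphi-\Phi(\rho))$, so that $\dot\cE=-2\cW$. Fix $R\ge2\alpha$ and put $S_R=\sum u\ind_{u>R}$. Only constants with a subscript $R$ depend on $R$. We have
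\[
\|v\ind_{u\le R}\|^2\le C_R\min(n,\cW),\qquad\Phi(R)S_R\le\sum u\varphi\ind_{u>R}\le C\cW.
\]
Now $\cE=\sup\langle v,w\rangle^2/\cD(w)$, over $w$ of zero mean. On $\{u\le R\}$ we use Poincar\'e's inequality. On $\{u>R\}$ we use the Cauchy--Schwarz inequality with the weight $\varphi$, and then Lemmas \ref{stein}(a) and \ref{one}(b). This gives
\begin{equation}\label{nash}
\cE\le C_RN^2\min(n,\cW)+C\Lambda(S_R/n)^\kappa\,\cW.
\end{equation}
Thus $1/\cW\le C_RN^2/\cE+C(\Lambda/\cE)^{1/(1+\kappa)}(n\Phi(R))^{-\kappa/(1+\kappa)}$. Integrating, the energy falls from $\cE_1$ to $\cE_2$ in a time at most
\begin{equation}\label{time}
C_RN^2\log\frac{\cE_1}{\cE_2}+C\Lambda\Big(\frac{\cE_1}{n\Lambda\Phi(R)}\Big)^{\kappa/(1+\kappa)}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Pmac}(a) and (b)]
Take $R=2\alpha$. Since $\|v\|^2\le4d\,\cE$, part (b) follows from \eqref{time}. By \eqref{nash} we also have $\cE\le C\Lambda\cW$. As $\cE(0)\le k^2\Gamma(0)$, this gives $\Teq\le C\Lambda\log n$.

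The bound on $\Lambda$ is trivial unless $d\ge3$ and the integer $i$ attaining the maximum in its definition exceeds a large constant. In that case, place the particles in a cube of side $\ell=\lceil(k/i)^{1/d}\rceil\le N/100$, with at most $i$ per site. Then $\varphi\le\Phi(i)\le Cg(i)$ at all times, by Lemma \ref{stein}(a) applied at the point $i+2$. Choose $\psi:\T\to[0,1]$ equal to $1$ on the cube, with $|\Delta\psi|\le C\ell^{-2}$ and support of size at most $(10\ell)^d$. Then $\langle\psi,v_t\rangle\ge\frac9{10}k-Ct\ell^{d-2}g(i)$. Hence $\Teq\ge ck\ell^{2-d}/g(i)\ge c\Lambda$.
\end{proof}

\subsection{After melting}
\begin{proof}[Proof of Proposition \ref{Pmac}(c)]
Shift time so that $\Tme=0$. Then $\partial_tv_x=\sum_{y\sim x}a_{xy}(v_y-v_x)$, where the difference quotients $a_{xy}$ of $\Phi$ satisfy $c\le a\le g^\star$ and $|a-\Phi'(\rho)|\le C\|v\|_\infty$. By Poincar\'e's inequality, $\|v_t\|\le C\sqrt n\,e^{-ct/N^2}$.

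Functions of zero mean satisfy Nash's inequality $\|w\|^{2+4/d}\le C\cD(w)\|w\|_1^{4/d}$, and the adjoint evolution contracts $\ell^1$. So the adjoint evolution over a time $N^2$ has norm at most $Cn^{-1/2}$ from $\ell^1$ to $\ell^2$ on such functions. By duality, $\|v_{t+N^2}\|_\infty\le C\|v_t\|/\sqrt n$. In particular $\gamma\int_0^\infty\|v_t\|_\infty dt\le C$. The inequality $\frac d{dt}\|v\|^2\le-2\gamma(1-C\|v\|_\infty)\|v\|^2$ now gives $\|v_t\|\le C\sqrt n\,e^{-\gamma t}$, and then $\|v_t\|_\infty\le Ce^{-\gamma t}$.

By Taylor's formula, $\|\partial_t\Pi v+\gamma\Pi v\|\le C\gamma\sqrt n\,e^{-2\gamma t}$. Therefore
\[
\|\Pi v_t-e^{-\gamma(t-s)}\Pi v_s\|\le C\sqrt n\,e^{-\gamma(t+s)}.
\]
Finally, $y=v-\Pi v$ satisfies $\cD(y)\ge2\lambda\|y\|^2$ and
\[
\tfrac12\tfrac d{dt}\|y\|^2=-\sum_{\text{edges}}a\,(\nabla y)^2-\sum_{\text{edges}}(a-\Phi'(\rho))\,\nabla\Pi v\,\nabla y.
\]
For $t\ge CN^2$, Young's inequality gives $\frac d{dt}\|y\|^2\le-3\gamma\|y\|^2+C\gamma ne^{-4\gamma t}$. Hence $\|y_t\|^2\le Cne^{-3\gamma t}$ for all $t\ge0$.
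\end{proof}

\subsection{The melting time}
\begin{lemma}\label{melt}
Assume that $\Lambda=O(\omega)$.
\begin{enumerate}
\item[(a)] Fix $\varepsilon>0$. If $\sum(u_t-2\alpha)_+\le n^{1-\varepsilon}$, the solution has melted at time $t+N^2$.
\item[(b)] If $\cE(t)=o(n\omega)$, or if $\cE(t)=O(n\omega)$ and $\bar g=\infty$, it has melted at time $t+o(\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The hypothesis persists at later times. Let
\[
\mathcal H=\sum_x\int_0^{u_x}\log_+\frac{\Phi(r)}{\Phi(3\alpha)}\,dr,\qquad w=\big(\sqrt\varphi-\sqrt{\Phi(3\alpha)}\big)_+.
\]
Then $\dot{\mathcal H}\le-4\cD(w)$, and $w$ vanishes on half of $\T$. Distinguishing $u_x\le4\alpha$ from $u_x>4\alpha$, we see that the summand of $\mathcal H$ is at most $C(\log n)\,u_xw_x^2/g(\lceil u_x\rceil)$. By Lemma \ref{one}(b), $\mathcal H\le C(\log n)\Lambda n^{-\kappa\varepsilon}\cD(w)$. So $\mathcal H(t+N^2)=o(1)$, which implies melting.

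(b) By \eqref{time}, we have $\cE\le n^{1-2\varepsilon}N^2$ after a time
\[
\Big(C_R\,\varepsilon+C\big(\cE(t)/(n\omega\Phi(R))\big)^{\kappa/(1+\kappa)}\Big)\omega.
\]
At some point of the next interval of length $N^2$ we have $\sum(u-2\alpha)_+\le C\cW\le Cn^{1-2\varepsilon}$, and (a) applies. We conclude by choosing $R$ large and then $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(a)]
Here $\Lambda=O(\omega)$. For $d\le2$, Lemma \ref{melt}(b) applies at time $0$, because $\cE(0)\le k^2\Gamma(0)\le Cn\Lambda$. For $d\ge3$, the proof of Lemma \ref{one}(b) shows that $\Lambda$ may be replaced in \eqref{nash} by $\varepsilon_RN^2$, where $\varepsilon_R=\sup_{i\ge R}i^{1-2/d}/g(i)$. So $\cE\le C_RnN^2$ after a time $C\varepsilon_R\omega$, and Lemma \ref{melt}(b) applies from then on. It remains to let $R\to\infty$.
\end{proof}

Call a configuration \emph{localised} if it is supported in a cube $\{|x-z|_\infty\le N/10\}$. Let $\Tloc\le\Tme$ be the largest melting time of a localised configuration.

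\begin{proof}[Proof of Theorem \ref{T3}(b)]
We prove the same asymptotics for $\Tloc$ as well. Put
\[
T_0=n\Gamma(0)\asymp\Lambda,\qquad q(s)=\bar g-\Phi(\rho-s),\qquad\Theta=T_0\int_0^\rho\frac{ds}{q(s)},\qquad e=\sqrt{\cE/(nT_0)}\le\rho.
\]
Since $g$ is bounded, $\sum J(u_0)\le Cn$, and so $\int_0^\infty\cD(\sqrt\varphi)\,dt\le Cn$. As $T_0\gg N^2$, Poincar\'e's inequality shows that $\avg|\varphi-\avg\varphi|=o(1)$ outside a set of times of measure $o(T_0)$. Call these times good. Define $s=s(t)$ by $\Phi(\rho-s)=\avg\varphi$; this is the density of condensed particles.

Consider a good time. Half of the sites have $u\le2\rho$. Hence $\rho-s$ is bounded, and $u=\rho-s+o(1)$ on all but $o(n)$ sites. The function $(r-\rho)(\Phi(r)-\Phi(\rho))$ is the sum of $(\bar g-\Phi(\rho))r$ and of a continuous function which is $o(r)$ at infinity. This gives the first relation in
\begin{equation}\label{good}
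\cW/n=s\,q(s)+o(1),\qquad e\le s+o(1).
\end{equation}
For the second, write $u=u\wedge3\alpha+(u-3\alpha)_+$ and centre both parts. The first part has squared norm $\|\cdot\|_{-1}^2$ at most $CnN^2=o(nT_0)$. The second has mass $(s+o(1))n$, and $\Gamma\le\Gamma(0)$.

The function $e$ is non-increasing. By \eqref{good}, $T_0\dot e\le-q(e)+o(1)$ at good times, as long as $e$ exceeds a fixed positive number. So $e=o(1)$ at some time $(1+o(1))\Theta$. Lemma \ref{melt}(b) for $d=2$, and Proposition \ref{Pmac}(b) for $d\ge3$, give $\Tme\le(1+o(1))\Theta$.

Conversely, start from $k\delta_0$. Let $f$ solve $T_0\dot f=-q(f)$ with $f(0)=\rho$; it is positive on $[0,\Theta)$. Put $z=\langle\Gamma,u\rangle/T_0$, so that $|z|\le e$ and $T_0\dot z=\avg\varphi-\varphi(0)\ge-q(s)$. The quantity
\[
y=\frac{\|v-f\,(n\delta_0-1)\|_{-1}^2}{nT_0}=e^2-2fz+f^2
\]
vanishes at time $0$ and always satisfies $T_0\dot y\le C$. At good times, since $q$ is increasing,
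\[
\tfrac12T_0\dot y\le-\cW/n+fq(s)+(z-f)q(f)\le-(s-f)\big(q(s)-q(f)\big)+o(1)\le o(1).
\]
Thus $y=o(1)$ and $e=f+o(1)$ on $[0,\Theta]$. A melted solution has $e=o(1)$, so $\Tloc\ge(1-o(1))\Theta$.
\end{proof}

\subsection{The slowest mode}
We have $\Tme\le\Teq\le\Tme+\frac{\log n}{2\gamma}+CN^2$, by Proposition \ref{Pmac}(c). This proves the first assertion of Theorem \ref{T3} when $\Teq/\omega\to\infty$. Assume from now on that $\Teq=O(\omega)$, so that $\Lambda=O(\omega)$. We must find a solution whose first Fourier mode is still large at time $\Tme$.

\begin{lemma}\label{loc}
$\Tme=\Tloc+o(\omega)$.
\end{lemma}
\begin{proof}
For $d\le2$ this follows from the last two proofs. Let $d\ge3$. Then $\Lambda=O(\omega)$ forces $\bar g=\infty$. We use the classical bounds $-CN^{2-d}\le\Gamma(x)\le C(1+|x|)^{2-d}$.

Fix $\eta$ and a site $z$. Let $\eta^{\mathrm{far}}$ be the part of $\eta$ outside $\{|x-z|_\infty\le N/10\}$. Let $u'$ be the solution started from the localised configuration obtained by moving these particles to $z$. The potential $V_t=\Gamma*(u_t-u'_t-\eta^{\mathrm{far}})$ satisfies $V_0\le CN^2$. At a spatial maximum of $V_t$ we have $0\le-\Delta V_t\le u_t-u'_t+\rho$, and therefore
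\[
\partial_tV_t=\Phi(u'_t)-\Phi(u_t)+\avg\Phi(u_t)-\avg\Phi(u'_t)\le2g^\star\rho.
\]
So $V_t\le C(N^2+t)$. At $t=\Tloc$, both $\Gamma*u'_t(z)$ and $\Gamma*\eta^{\mathrm{far}}(z)$ are at most $CN^2$. Hence $\Gamma*u_t(z)\le C\omega$. Since $z$ is arbitrary, $\cE(t)=\langle u_t,\Gamma*u_t\rangle\le Cn\omega$, and Lemma \ref{melt}(b) concludes.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T3}]
Take a configuration supported in $\{|x|_\infty\le N/10\}$ whose melting time is $\Tloc$. For a direction $i$ and an integer $a\in(N/5,4N/5)$, let $\sigma$ be the reflection $x_i\mapsto a-x_i$. Put
\[
\psi_\sigma(x)=\sin\big(2\pi(a/2-x_i)/N\big),\qquad Y_\sigma(t)=\langle\psi_\sigma,u_t\rangle.
\]
The half torus $\{\psi_\sigma>0\}$ contains the initial support. On this set, $u-u\circ\sigma$ solves a linear system with non-negative off-diagonal coefficients, so it stays non-negative. Hence
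\begin{equation}\label{refl}
Y_\sigma=\tfrac12\sum|\psi_\sigma||u-u\circ\sigma|,\qquad\dot Y_\sigma=-\tfrac\lambda2\sum|\psi_\sigma||\varphi-\varphi\circ\sigma|.
\end{equation}

We claim that $\|v\|_1\le C\max_\sigma Y_\sigma$. Let $x,y$ lie on a line in direction $i$. At least $N/10$ points of this line are images of $x$ by one of our reflections and of $y$ by another, and are at distance at least $N/50$ from both. For these reflections, $|\psi_\sigma|\ge c$ at $x$, respectively at $y$. We bound $|u_x-u_y|$ by the triangle inequality through such points and average. With $\avg_i$ the average in direction $i$, this gives $\|u-\avg_iu\|_1\le C\max_\sigma Y_\sigma$. The claim follows, since $\|v\|_1\le\sum_i\|u-\avg_iu\|_1$.

Fix $\varepsilon>0$ and let $s=(\Tloc-2N^2)_+$. Then $\|v_s\|_1\ge n^{1-\varepsilon}$. This follows from Lemma \ref{melt}(a) if $s>0$, and from the size of the support if $s=0$. So $Y_\sigma(s)\ge cn^{1-\varepsilon}$ for some $\sigma$. By \eqref{refl}, $\dot Y_\sigma\ge-\lambda g^\star Y_\sigma$, and Lemma \ref{loc} gives $Y_\sigma(\Tme)\ge n^{1-2\varepsilon}$. After $\Tme$, \eqref{refl} gives $\dot Y_\sigma\ge-\gamma(1+C\|v\|_\infty)Y_\sigma$. By Proposition \ref{Pmac}(c),
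\[
\|v_t\|\ge Y_\sigma(t)/\sqrt n\ge cn^{-2\varepsilon}A(t).
\]
Hence $\Teq\ge\Tme+\frac{\log n}{2\gamma}-o(\omega)$.
\end{proof}

\section{Entropy inequalities}\label{S7}
\subsection{Proof of Proposition \ref{Pbox}}
Write $Q=Q_B(\mu)$, $D=D_B(\mu)$, $\E=\E_\mu$ and $\nu=\nu_r$. Let $h=\lceil\log^2m\rceil$ and $S=\sum_x(\eta_x-h)_+$. Note that $G\le g^\star r\le C$ and $Q\le C\Lambda_\ell D$.

\emph{Step 1: concentration of $G$.} Take $\tau$ from Lemma \ref{stein} with $u=r$. Then
\[
\sum_x\bb\tau(\eta_x)=m(r-r_h)-S+(\varphi-G)\sum_x\tau(\eta_x).
\]
Here $0\le m(r-r_h)\le1$ and $\tau\le Ch$. Also $\sum_x\tau(\eta_x)\ge cm$, because half of the sites have $\eta_x\le2r$. We apply Lemma \ref{ibp} with $f(G)=-(G-\varphi)_+$. The quantity $y=m\E(G-\varphi)_+^2$ then satisfies $cy\le Ch\big(\sqrt{Q(y+1)}+1\big)$, which is the first bound below. The choice $f(G)=(\varphi-G)_+$ gives the second in the same way:
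\begin{equation}\label{conc}
m\E(G-\varphi)_+^2\le Ch^2(Q+1),\qquad m\E(G-\varphi)^2\le Ch^2(Q+1)+C\E S.
\end{equation}
The choice $f=1$ gives $\E S\le Ch\big(1+\sqrt{mQ}+m\E(\varphi-G)_+\big)$. By the first bound in \eqref{conc},
\begin{equation}\label{S1}
\E S\le Ch^2\big(\sqrt{m(Q+1)}+m(\varphi-\E G)_+\big).
\end{equation}

\emph{Step 2: high sites.} Let $\varphi_1=\Phi(3\alpha)$. Choose constants $i_1\in\N$ and $\varepsilon\in(0,1)$ with $g(i_1)\ge(1+\varepsilon)^3\varphi_1$. By \eqref{conc}, $\mu(G>\varphi_1)\le Ch^2(Q+1)/m$. Put $w=\sqrt{\hat\mu}-\avg_B\sqrt{\hat\mu}$, so that $\hat\mu\le(1+\varepsilon/2)\avg_B\hat\mu+Cw^2$. For any functions $\psi_x\ge0$, \eqref{lift} yields
\begin{equation}\label{tail}
\E\sum_xg(\eta_x)\psi_x(\eta_x-1)\le(1+\varepsilon)\,\E\Big[G\sum_x\psi_x(\eta_x)\Big]+C\sum_{\xi,x}\psi_x(\xi_x)w(\xi,x)^2.
\end{equation}
The diagonal terms of the average, which amount to $1/m$ times the left side, have been absorbed.

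Let $s(i)=(1+\varepsilon)^{i-h}$ for $i\le h$, and $s(i)=1+\varepsilon(i-h)$ for $i\ge h$. Then $s(i+1)\le(1+\varepsilon)s(i)$, and $Y=\sum_xs(\eta_x)$ satisfies $\varepsilon S\le Y\le Cm$. We take $\psi_x(i)=\ind_{i\ge i_1}s(i+1)/g(i+1)$ in \eqref{tail}, and bound the last term by Lemma \ref{one}(b) with $z=\xi+1$. This gives
\[
\E Y-1\le(1+\varepsilon)^{-1}\E Y+Cm\,\mu(G>\varphi_1)+C\Lambda_\ell D,
\]
and therefore
\begin{equation}\label{S2}
\E S\le Ch^2(\Lambda_\ell D+1).
\end{equation}

Next, fix $x$ and take $\psi_y=0$ for $y\ne x$. The choice $\psi_x=\ind_{\{i\}}$ gives $\mu(\eta_x=i+1)\le C\mu(\eta_x=i)+CQ$. The choice $\psi_x=\ind_{[i_1,\infty)}$ gives $\mu(\eta_x>i_1)\le C\mu(\eta_x=i_1)+CQ+Ch^2/m$. Adding up, we obtain
\begin{equation}\label{hardy}
\mu(\eta_x=0)+Q_B(\mu)\ge c.
\end{equation}
The same proof gives \eqref{hardy} with $j-1$ particles.

\emph{Step 3: spectral gap.} Consider the mean-field generator
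\[
\mathcal Lf(\eta)=\frac1m\sum_{x,y\in B}g(\eta_x)\big(f(\eta-\delta_x+\delta_y)-f(\eta)\big).
\]
For $f$ on $\Omega_{B,j}$, let $F_x(\xi)=f(\xi+\delta_x)$ and $U_x=F_x-\avg_yF_y$. Write $\pi'=\pi_{B,j-1}$. By \eqref{lift}, there is $Z>0$ such that
\[
\pi_{B,j}[f'\,(-\mathcal Lf)]=Z\sum_x\pi'\big[U_x\,f'(\cdot+\delta_x)\big]\qquad\text{for all }f'.
\]
Moreover $(\mathcal Lf)(\xi+\delta_x)=\mathcal LF_x(\xi)-(g(\xi_x+1)-g(\xi_x))U_x(\xi)$. Suppose that $-\mathcal Lf=\vartheta f$ with $\vartheta>0$, and take $f'=-\mathcal Lf$. Since $\sum_xU_x=0$,
\[
\vartheta\sum_x\pi'[U_x^2]\ge\sum_x\Big(\pi'[U_x(-\mathcal LU_x)]+g(1)\,\pi'[U_x^2\ind_{\xi_x=0}]\Big)\ge c\sum_x\pi'[U_x^2].
\]
The last step is \eqref{hardy} for the measure proportional to $U_x^2\pi'$. So the spectral gap of $\mathcal L$ is at least $c$.

\emph{Step 4: an inequality with a defect.} For a probability $q$ on $\{0,\dots,j\}$, let
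\[
\mathfrak d(q)=\sum_{i\ge0}\big(\sqrt{g(i+1)q(i+1)}-\sqrt{\varphi q(i)}\big)^2.
\]
We have $\nu(i+l)\le Ce^{-cl}\nu(i)$ for all $i,l\ge0$. By Young's convolution inequality, this implies $\nu[(f-f(0))^2]\le C\nu[(f(\cdot+1)-f)^2]$. With $f=\sqrt{q/\nu}$ we get
\[
\sum(\sqrt q-\sqrt\nu)^2\le2\operatorname{Var}_\nu f\le C\mathfrak d(q).
\]
Since $x\log x-x+1\le C(\sqrt x-1)^2(1+\log_+x)$, we have $H(q|\nu)\le C\sum(\sqrt q-\sqrt\nu)^2(1-\log\nu)$. We use \eqref{crude}, and bound the square by $q+\nu$ for $i>2h$. The result is
\begin{equation}\label{site}
H(q|\nu)\le Ch^2\Big(\mathfrak d(q)+\sum_iq(i)(i-h)_+\Big)+1/m.
\end{equation}

Now order the sites as $x_1,\dots,x_m$ uniformly at random. Let $q_l$ be the law of $\eta_{x_l}$ given $\eta_{x_1},\dots,\eta_{x_{l-1}}$. By the chain rule,
\[
H(\mu|\pi_{B,j})\le H(\mu|\nu^{\otimes B})=\sum_l\E H(q_l|\nu).
\]
Fix $l<m$, and put $x=x_l$ and $A=\{x_{l+1},\dots,x_m\}$. Let $\mathcal C_i$ be the event that the earlier sites take prescribed values and that $x$ carries $i$ particles. By \eqref{lift},
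\[
g(i+1)\mu(\mathcal C_{i+1})=\sum_{\xi\in\mathcal C_i}\hat\mu(\xi,x),\qquad\E[G_A;\mathcal C_i]=\sum_{\xi\in\mathcal C_i}\avg_{y\in A}\hat\mu(\xi,y).
\]
The function $(a,a')\mapsto(\sqrt a-\sqrt{a'})^2$ is homogeneous and subadditive. Hence
\[
\E\,\mathfrak d(q_l)\le2\avg_{y\in A}\sum_\xi\big(\sqrt{\hat\mu(\xi,x)}-\sqrt{\hat\mu(\xi,y)}\big)^2+C\,\E(G_A-\varphi)^2.
\]
We average over the ordering. The first term becomes $4Q/(m-1)$. As $G_A$ is a sample mean and $\avg_xg(\eta_x)^2\le C(h+S)$, the second is at most $C\E(G-\varphi)^2+C(h+\E S)/|A|$. For $l=m$, the average of $\E\mathfrak d(q_m)$ is at most $\E G+\varphi\le C$. Summing over $l$ and using \eqref{site} and \eqref{conc}, we obtain
\begin{equation}\label{defect}
H(\mu|\pi_{B,j})+m\E(G-\varphi)^2\le Ch^4(Q+\E S+1).
\end{equation}
Together with \eqref{S1}, this proves \eqref{box2}.

\emph{Step 5: removing the defect.} In this step $\pi=\pi_{B,j}$. By \eqref{S2}, the right side of \eqref{defect} is at most $Ch^6(\Lambda_\ell D+1)$. Let $f=\sqrt{\mu/\pi}$ and $\tilde f=f-\pi[f]$. By Step 3, $\pi[\tilde f^2]\le CQ$. Applying the last bound to the measure proportional to $\tilde f^2\pi$, we get
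\[
\Ent_\pi(\tilde f^2)+m\,\pi[\tilde f^2(G-\varphi)^2]\le Ch^6\Lambda_\ell D.
\]
Rothaus' inequality \cite{Rot} states that $\Ent_\pi(f^2)\le\Ent_\pi(\tilde f^2)+2\pi[\tilde f^2]$. This bounds the entropy in \eqref{box1}. Finally, $\pi[G]=\varphi\,\nu^{*m}(j-1)/\nu^{*m}(j)=\varphi+O(1/m)$ by \eqref{llt}. Since $f^2=\pi[f]^2+\tilde f(\tilde f+2\pi[f])$,
\[
|\E G-\varphi|\le C/m+3\,\pi[\tilde f^2(G-\varphi)^2]^{1/2}.
\]
This completes the proof of \eqref{box1}.\qed

\subsection{Proof of Proposition \ref{Psharp}}
The idea is to add a deterministic number of fictitious particles to each box. The box counts then look like those of independent walkers of rate $\Phi'(\rho)$, for which the optimal constant is that of a single walker.

Write $H=H(\mu)$ and $I=I(\mu)$. We use the $L$-partition with $L=\lfloor n^{\beta/(10d)}\rfloor$. Put $\delta=n^{-\beta/4}$ and $\cG=\{\max_B|\rho_B-\rho|\le\delta\}$. By Chernoff's bound, $\pi(\cG^c)\le\exp(-cn^{1-3\beta/5})$, and so $\mu(\cG^c)\le e^{-\sqrt n}$. Below, $\cG^c$ only contributes terms bounded by $n^C\mu(\cG^c)$, which we include in the other errors.

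\emph{Step 1: inside the boxes.} Let $\bar G_B=\E_\mu[G_B|M]$, and define
\begin{gather*}
U=\sum_Bm_B\E_\mu[(\rho_B-\rho)^2;\cG],\qquad\mathcal R=(\log n)^{12}L^{-2}\Lambda I+L^{2d}/n,\\
V=\sum_Bm_B\E_\mu\big[\big(\bar G_B-\Phi(\rho)-\Phi'(\rho)(\rho_B-\rho)\big)^2;\cG\big].
\end{gather*}
We apply \eqref{box1} to each $\mu^B$. With \eqref{split}, Jensen's inequality and Taylor's formula, this gives the first two bounds in
\begin{equation}\label{three}
H\le H(p|p_\pi)+C\mathcal R,\qquad V\le C\mathcal R+C\delta^2U,\qquad U\le C(H+L^d\log n).
\end{equation}
For the third, \eqref{llt} and \eqref{ppi} give $-\log p_\pi(M)\ge\sum_Bm_BJ(\rho_B)-\log n$. Also $H(p|p_\pi)\le H$, and the Shannon entropy of $p$ is at most $L^d\log(k+1)$.

\emph{Step 2: independent walkers.} Let $a_B=\lfloor(\chi-\rho)m_B\rfloor$, which may be negative, and $k'=k+\sum_Ba_B=\chi n+O(L^d)$. Let $p_0$ be the law of $M$ under which $(M_B+a_B)_B$ is multinomial with $k'$ trials and probabilities $m_B/n$. Equivalently, the $M_B+a_B$ are independent Poisson variables of means $\chi m_B$, conditioned on their sum. We compare \eqref{ppi} and \eqref{llt} with the same formulas for the Poisson law. The Gaussian terms cancel, and on $\cG$ we get
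\[
|\log(p_0/p_\pi)|\le C\delta\Big(\sum_Bm_B(\rho_B-\rho)^2+L^d\Big).
\]
With $q=p\ind_\cG$, it follows that
\begin{equation}\label{multi}
H(p|p_\pi)\le\Ent_{p_0}(q/p_0)+C\delta(U+L^d).
\end{equation}

View $q/p_0$ as a symmetric function of $k'$ independent uniform points of $\T$. Tensorisation of the entropy gives
\[
\Ent_{p_0}(q/p_0)\le\sum_K\ent(F'_K),\qquad F'_K(x)=q(K+\delta_B)\,\frac{K_B+1+a_B}{m_B}\quad(x\in B).
\]
Here $K$ ranges over the vectors of box counts with $k-1$ particles. We compare $\Phi'(\rho)F'_K$ with
\[
F_K(x)=p(K+\delta_B)\,\bar G_B(K+\delta_B)=\sum_{\xi:\,M(\xi)=K}\avg_{y\in B}\hat\mu(\xi,y)\qquad(x\in B).
\]
The functional $\ent$ is convex and homogeneous, and it decreases under averaging in boxes. By Lemma \ref{one}(c),
\[
\sum_K\ent(F_K)\le\sum_\xi\ent(\hat\mu(\xi,\cdot))\le\Big(\frac{N^2}{8\pi^2}+1\Big)I.
\]
Since $\chi\Phi'(\rho)=\Phi(\rho)$, we have
\[
\Phi'(\rho)\frac{M_B+a_B}{m_B}=\Phi(\rho)+\Phi'(\rho)(\rho_B-\rho)+O(1/m_B),
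\]
and this is bounded below on $\cG$. Therefore $\sum_K\|\sqrt{\Phi'(\rho)F'_K}-\sqrt{F_K}\|^2\le C(V+\mathcal R)$. By Lemma \ref{one}(d),
\[
\Phi'(\rho)\Ent_{p_0}(q/p_0)\le\Big(1+\frac1L\Big)\Big(\frac{N^2}{8\pi^2}+1\Big)I+CL(\log n)(V+\mathcal R).
\]
We combine this with \eqref{three} and \eqref{multi}, and use $\lambda\le4\pi^2/N^2$ and $L\delta\log n\le1$. The outcome is
\[
H\le\frac I{2\gamma}+\frac{C(\log n)^{13}}L\,\Lambda I+C\delta\,(H+L^d\log n).
\]
As $L\asymp n^{2b}$ and $\delta L^d\le n^{-3\beta/20}$, this proves \eqref{sharp}.

\emph{Step 3: the drift.} Let $e$ be a unit vector in the range of $\Pi$, and put $\psi(i)=g(i)-\Phi(\rho)-\Phi'(\rho)(i-\rho)$. We must bound $\E_\mu\langle e,\psi(\eta)\rangle$. Write $e=\bar e+e'$, where $\bar e$ is the average of $e$ in each box. By the Cauchy--Schwarz inequality, the square of the contribution of $\bar e$ is at most $C(V+\mathcal R)$.

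For $e'$, we have $\|e'\|_\infty\le C/(L\sqrt n)$. Under $\nu_\rho$, the function $\psi$ is centred and has exponential tails. Also $H(\mu|\nu_\rho^{\otimes\T})\le H+\log n\le2n^{1-\beta}$. We apply the entropy inequality with the parameter $s=L\sqrt{H+\log n}$, for which $s\|e'\|_\infty=o(1)$. It gives
\[
|\E_\mu\langle e',\psi(\eta)\rangle|\le\frac{H+\log n+Cs^2\|e'\|^2}s\le\frac CL\sqrt{H+\log n}.
\]
Since $H\le C(\Lambda I+1)$ by \eqref{sharp}, these bounds and \eqref{three} give \eqref{drift}.\qed

\appendix
\section{Proof of Lemma \ref{stein}}
Write $\nu=\nu_u$. The ratios $\nu(i+1)/\nu(i)=\varphi/g(i+1)$ are non-increasing.

(a) Since $g$ is monotone and $\nu[\zeta g(\zeta)]=\varphi(u+1)$,
\[
0\le\nu[(\zeta-i)(g(\zeta)-g(i))]=\varphi+(i-u)(g(i)-\varphi).
\]
In particular $g(i)\le2\varphi$ for $i\le u-1$. So $g(\lceil u\rceil)\le2\varphi+2g^\star\le C\varphi$ when $u\ge\alpha$.

(b) If $g(h)<\varphi$, then $\nu$ increases on $[0,h]$ and $u\ge h/2$, a contradiction. By the monotonicity of the ratios, the law of $\zeta-h$ given $\zeta\ge h$ is stochastically smaller than $\nu$. Hence $u-u_h=\nu[(\zeta-h)_+]\le u\,\nu(\zeta\ge h)$.

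(c) Set $\tau(i)=\operatorname{Cov}_\nu(\zeta\wedge h,\ind_{\zeta>i})/(\varphi\nu(i))\ge0$. The equation follows by subtracting consecutive covariances. Let $P=\nu(\zeta>i)\nu(\zeta\le i)$. The covariance is at most $hP$. For $i<h$ it is at least $P\ge\nu(i)\nu(i+1)$, which gives the lower bound.

Let $i_0$ be a mode of $\nu$. By Markov's inequality, $\nu(i_0)\ge1/(4u+2)$. If $i+1\ge i_0$, the monotonicity of the ratios gives $\nu(\zeta>i)\le\nu(i+1)/\nu(i_0)$. Otherwise $\varphi\ge g(1)$ and $\nu(\zeta\le i)\le\nu(i)/\nu(i_0)$. In both cases $P\le\varphi\nu(i)/(g(1)\nu(i_0))$, which gives the upper bound.\qed

\section{Proof of Lemma \ref{one}}
(a) This is H\"older's inequality combined with the Sobolev inequality of exponent $2(d+1)/d$.

(b) For $d\le2$, use $g\ge g(1)$ and the standard bound $\|w\|_\infty^2\le C\ell^{-d}\Lambda_\ell\cD_B(w)$. For $d\ge3$, we have $z/g(\lceil z\rceil)\le z^{2/d}\,\lceil z\rceil^{1-2/d}/g(\lceil z\rceil)\le Cz^{2/d}\Lambda_\ell/\ell^2$. We conclude by H\"older's inequality and the Sobolev inequality $\|w\|_{2d/(d-2)}^2\le C\cD_B(w)$.

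(c) By tensorisation we may take $d=1$. Let $\tilde F$ be the linear interpolation of $F$ on the circle of length $N$. The optimal logarithmic Sobolev inequality on this circle \cite{Wei} reads
\[
\int\tilde F\log\frac{\tilde F}{\avg\tilde F}\le\frac{N^2}{8\pi^2}\int\frac{(\tilde F')^2}{\tilde F}.
\]
On an edge with endpoint values $a,a'$, the last integral equals $(a-a')(\log a-\log a')$. The same quantity bounds the gap between $x\log x$ and its chord over $[a,a']$. Since $\avg\tilde F=\avg F$, the claim follows.

(d) The gradient of $\ent(F)$ with respect to $\sqrt F$ is $2\sqrt F\log(F/\avg F)$. For $0\le x\le n$ we have $x\log^2x\le C(\log n)(x\log x-x+1)$. So the squared norm of this gradient is at most $C(\log n)\ent(F)$.\qed

\section*{List of symbols}
\begin{description}
\item[$n,\rho,\alpha$] Number of sites, density, limiting density.
\item[$\nu_r,\Phi,\chi,J$] One-site law, its fugacity, its variance, the rate function.
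\item[$\lambda,\gamma,\Pi,\Gamma$] Gap of $-\Delta$, the rate $\lambda\Phi'(\rho)$, first eigenprojection, Green function.
\item[$\omega,\Lambda$] The scale $N^2\log N$, the time scale of condensates.
\item[$\Teq,\Tme,\Tloc$] Equilibrium time, melting time, melting time of localised data.
\item[$H,I,D,Q$] Entropy, entropy production, Dirichlet form, mean-field form.
\item[$G_B,M_B,\rho_B$] Mean jump rate, number of particles and density in the box $B$.
\end{description}

\end{document}
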